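\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Thmintro}{Theorem}
\renewcommand{\theThmintro}{\Alph{Thmintro}}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}\newcommand{\fX}{\mathfrak X}
\newcommand{\cU}{\mathcal U}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbf T}\newcommand{\ba}{\bar\alpha}
\newcommand{\ii}{\mathrm i}\newcommand{\fps}{[[h]]}
\newcommand{\KZ}{\mathrm{KZ}}\newcommand{\id}{\mathrm{id}}
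\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Monodromy of the Casimir connection of a symmetric space: relative braid groups and Letzter--Kolb coideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetric pair $\fk<\fg$ determines a flat connection on the regular part of a Cartan subspace, with residues given by Casimir operators of $\fk$ in rank one. We prove, for all symmetric pairs of finite type, that its monodromy is the action of the relative braid group by rank one quasi-$K$-matrices and Lusztig operators attached to the standard Letzter--Kolb coideal. The result holds both formally and for every $q>0$. It is the analogue for symmetric spaces of Toledano Laredo's theorem on quantum Weyl groups, which is reproved along the way. The proof constructs the coideal from the cyclotomic Knizhnik--Zamolodchikov equations with an irregular singularity, and identifies the quasi-$K$-matrix with a Stokes matrix.
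\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A quantized enveloping algebra $U_h(\fg)$ produces representations of two kinds of braid groups. The $R$-matrix gives an action of Artin's braid group on tensor powers, and by the theorem of Kohno and Drinfeld \cite{Dr} this is the monodromy of the Knizhnik--Zamolodchikov (KZ) equations. Lusztig's operators give an action of the braid group of the Weyl group on every finite dimensional module. De Concini and Toledano Laredo conjectured that this second action is the monodromy of the \emph{Casimir connection} \cite{FMTV,MT}. Toledano Laredo proved this, first for $\mathfrak{sl}_n$ and then in general \cite{TL1,TL2,TL3}, and with Appel he extended it to Kac--Moody algebras \cite{AT}.

Our subject is the corresponding picture for symmetric spaces. Let $\theta$ be an involution of a complex semisimple Lie algebra $\fg$, with fixed point subalgebra $\fk$. Letzter \cite{Le} and Kolb \cite{Ko} quantized $U(\fk)$ as a coideal $B\subset U_h(\fg)$. The first half of the picture is due to De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY}. They showed that $B$ is a twisting of the quasi-coaction defined by Enriquez's cyclotomic KZ-equations \cite{En}, and deduced a Kohno--Drinfeld theorem for braid groups of type B.

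On the algebraic side the second half exists as well. Kolb and Pellegrini \cite{KP} conjectured that $B$ carries an action of the braid group of the restricted root system. After work of Dobson and Kolb \cite{DK}, this action was constructed in all finite types by Wang and Zhang \cite{WZ}. On $U_h(\fg)$-modules its generators are
\[
\bT_j=\fX_j\,T_{r_j}^{-1},
\]
where $T_{r_j}$ is the Lusztig operator of a simple restricted reflection and $\fX_j$ is a rank one \emph{quasi-$K$-matrix} \cite{BW,BK}. On the analytic side, the natural counterpart is the connection
\[
\nabla^\fk=d-\frac{h}{\pi\ii}\sum_{\alpha\in\Sigma^+}C^\fk_\alpha\,\frac{d\alpha}{\alpha}
\]
on the regular part of a Cartan subspace $\fa$. Here $\Sigma$ is the restricted root system and $C^\fk_\alpha$ is the Casimir operator of $\fk\cap(\fg_\alpha+\fg_{-\alpha})$. Bodish and Motorin \cite{BM} recently obtained a Kohno--Drinfeld theorem for these quantum Weyl groups in the setting of the nonstandard deformation of $\mathfrak{so}_m$, that is, in type AI. To our knowledge the general case has been open. We settle it by an argument that is uniform in the type.

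Let $G$ be the simply connected group of $\fg$ and put $K=G^\theta$. Write $\cU(K)$ for the product of the algebras $\End(V)$ over the irreducible representations of $K$. Throughout, $B$ is the coideal with the standard parameter, and $\hat B$ is its closure with respect to the finite dimensional $U_h(\fg)$-modules.

\begin{Thmintro}[Theorem \ref{thm:main}]\label{thm:A}
For every symmetric pair the operators $\bT_j$ belong to $\hat B$. There is an isomorphism $\hat B\cong\cU(K)\fps$, equal to the identity modulo $h$, which maps them to the generators of the monodromy of $\nabla^\fk$. In particular, on every finite dimensional $U_h(\fg)$-module, and on every direct summand of its restriction to $B$, the two representations of the relative braid group are equivalent.
\end{Thmintro}

The first assertion means that the $\bT_j$ commute with all $B$-module maps between such modules. In the quasi-split case this is known from explicit formulas \cite{WZ2}.

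The isomorphism in Theorem \ref{thm:A} is compatible with the coactions, and it comes from differential equations. Fix a regular element $\mu\in\fa$ and add the term $\ii\mu$ to the KZ-equations. This creates an irregular singularity at infinity.

\begin{Thmintro}[Theorem \ref{thm:main} and Corollary \ref{cor:stokes}]\label{thm:B}
Up to explicit factors coming from the centralizer of $\fa$, the connection matrices from $0$ to $\infty$ of these equations twist the cyclotomic KZ quasi-coaction into the coaction of $U_h(\fg)$ on $B$. Under this twisting, the quasi-$K$-matrix of $B$ becomes an explicit conjugate of a Stokes matrix of the equation
\[
F'(x)=\Bigl(-\ii\mu+\frac{h}{\pi\ii}\,\frac{C^\fk}{x}\Bigr)F(x),
\]
where $C^\fk$ is the Casimir operator of $\fk$.
\end{Thmintro}

For the standard parameter this gives a formula for the twist whose existence was proved cohomologically in \cite{DNTY}. The comparison also specializes.

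\begin{Thmintro}[Theorem \ref{thm:analytic}]\label{thm:C}
Let $V$ be a finite dimensional $\fg$-module. The monodromy of $\nabla^\fk$ on $V$ is equivalent to the representation by the operators $\bT_j$ on its quantum analogue $V_q$, $q=e^h$, for all real $h$, and for all complex $h$ outside a discrete set.
\end{Thmintro}

Several ingredients of the proof have predecessors. Equations combining the KZ and Casimir connections were found in \cite{FMTV}. Toledano Laredo \cite{TL3} constructed a Drinfeld twist from them, and our element $J$ is a version of his twist relative to a Levi subalgebra. The relation of Stokes data to quantum Weyl groups and $R$-matrices goes back to Boalch \cite{Bo} and to Toledano Laredo and Xu \cite{TX}. Xu \cite{Xu} obtained solutions of the reflection equation from Stokes matrices of cyclotomic KZ-equations.

The main new point is the following. The connection $\nabla^\fk$ stays flat when it is conjugated by $e^{\ii\nu}$, where $\nu\in\fa$ is the variable. Far from the walls the terms of nonzero weight then oscillate, and what remains is the Casimir connection of $\fg$. So the monodromy around a wall is the monodromy for $\fg$ multiplied by a triangular Stokes factor, which is exactly the shape of $\bT_j$. We never compute the Stokes factors. Triangularity alone identifies the quantum group, then Lusztig's operators, then the coideal, and finally the quasi-$K$-matrices. In particular, neither the comparison theorem of \cite{DNTY} nor Toledano Laredo's theorem is used. The latter is the split case of Theorem \ref{thm:main}(i).

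Section \ref{sec:prelim} fixes conventions and lists the results we quote. Section \ref{sec:analysis} contains all the analysis. In Sections \ref{sec:qg} and \ref{sec:coideal} we recognize $U_h(\fg)$ and $B$ in the analytic data, and in Section \ref{sec:comparison} we prove the comparison theorems.

Some questions are left open. We do not treat the nonstandard parameters in the Hermitian case, nor $\fk$-modules that do not integrate to $K$. It would also be interesting to determine the exceptional set in Theorem \ref{thm:C}, and to pass to Kac--Moody algebras.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We put $q=e^h$ and $\hbar=h/\pi\ii$. Except in Section \ref{ssec:analytic}, $h$ is a formal variable. We fix a Cartan subalgebra $\fh$, simple roots $\alpha_i$ ($i\in I$) and Chevalley generators $e_i,f_i$. The invariant form is normalized so that the short roots of each simple factor have square length $2$. If it is nondegenerate on a subspace $\mathfrak s\subset\fg$, we denote by $t^{\mathfrak s}\in\mathfrak s\otimes\mathfrak s$ the dual tensor and by $C^{\mathfrak s}$ its image in $U(\fg)$. We write $t=t^\fg$.

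For a reductive group $H$, the multiplier algebra $\cU(H)$ is $\prod_V\End(V)$, with $V$ running over the irreducible representations. We call the factors \emph{blocks}. Limits and estimates are always understood in each block and in each order of $h$ separately. We use the leg notation of \cite{DNTY}, for example $X_{01,2}=(\Delta\otimes\id)(X)$ and $X_{0,12}=(\id\otimes\Delta)(X)$.

The primitive elements of $\cU(G)$ are the elements of $\fg$. By \cite[Section 2.1 and Appendix A]{DNTY}, a symmetric element $\xi\in\cU(G\times G)$ with $\xi_{12}+\xi_{0,12}=\xi_{01}+\xi_{01,2}$ has the form $v\otimes1+1\otimes v-\Delta(v)$.

\subsection{Symmetric pairs}\label{ssec:pairs}
Put $m_i=\exp(e_i)\exp(-f_i)\exp(e_i)$, and define $m_w$ for $w$ in the Weyl group by reduced words. Let $(X,\tau)$ be a Satake diagram. For $D\subset I$ denote by $\fg_D$ and $w_D$ the corresponding semisimple subalgebra and longest element.

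Call a $\tau$-orbit $\{j,\tau j\}\subset I\setminus X$ \emph{odd} if $\alpha_j(2\rho_X^\vee)$ is odd. Such an orbit has two elements. Choose $y_0\in\fh$ on which the two roots of each odd orbit take the values $1$ and $-1$, and all other simple roots vanish. Put
\[
z=\exp(\pi\ii y_0/2),\qquad \theta=\Ad(z\,m_{w_X})\circ\tau\circ\omega,
\]
where $\omega$ is the Chevalley involution. Every involution of $\fg$ is conjugate to one of this form \cite[Section 2]{Ko}. The group $K=G^\theta$ is connected.

Let $\fa=\{H\in\fh\mid\theta H=-H\}$. Its centralizer is $\fl=\fg_X+\fh=\fm\oplus\fa$, where $\fm=\fg_X+\fh^\theta\subset\fk$. On the center $\fz$ of $\fl$ we have $\theta=-\tau$, so $\fa=\fz^\tau$. The restricted root system $\Sigma$ has simple roots $\ba_j=\alpha_j|_\fa$, $j\in I\setminus X$, where $\ba_j=\ba_{\tau j}$. We fix $\mu\in\fa$ by requiring $\ba_j(\mu)=1$ for all $j$.

Unless stated otherwise, a \emph{weight} of an element of $\cU(G)$ is a weight for $\ad\fa$. The \emph{height} of a weight is its value on $\mu$. An element is \emph{positive} if all of its weights have positive height, and \emph{negative} elements are defined similarly. Note that $\theta$ changes the signs of weights.

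We need some standard facts, see \cite[Section 2]{DK} and \cite[Section 2]{WZ}. Let $D\supset X$ be $\tau$-stable, and define $i\mapsto i^*$ on $D$ by $w_D\alpha_i=-\alpha_{i^*}$. This map preserves $X$ and commutes with $\tau$. Hence $r_D=w_Dw_X$ is an involution that permutes the simple roots in $X$. Its inversions are the positive roots of $\fg_D$ outside $\fg_X$. For $D=X\cup\{j,\tau j\}$ we write $r_j$ for $r_D$. This element acts on $\fa$ as the reflection $s_j$ in $\ba_j$. Lengths add along reduced words of the restricted Weyl group, whose longest element corresponds to $r_I$. So the elements
\[
n_j=m_{r_j}^{-1}
\]
satisfy the braid relations of $\Sigma$.

These elements lie in $K$. Indeed, $m_{r_j}$ is fixed by $\omega$ and $\tau$ and commutes with $m_{w_X}$, so it suffices to see that $r_jy_0=y_0$. This is clear if $\alpha_j(y_0)=0$. Otherwise $j\ne\tau j$ is joined to $X$. By the list of rank one Satake diagrams, $j$ and $\tau j$ are then the ends of a component of $D$ of type A. Thus $j^*=\tau j$, and $w_Dy_0=y_0$ follows.

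Finally, choose $g\in\exp(\fa)$ with $\Ad g^2=\Ad z^2$. As $\tau\theta\tau=\Ad(z^{-2})\circ\theta$, the automorphism
\[
\tilde\tau=\Ad(g)\circ\tau
\]
commutes with $\theta$. It is trivial on $\fa$, and $\tilde\tau^2=\Ad g^2$.

\subsection{Casimir connections}
For $\alpha\in\Sigma^+$ denote by $C^\fg_\alpha$ and $C^\fk_\alpha$ the Casimir operators of $\fg_\alpha+\fg_{-\alpha}$ and of its intersection with $\fk$. We have
\[
t^\fk=\tfrac12(t+t^\theta),\qquad\text{where}\quad t^\theta=(\theta\otimes\id)(t).
\]
Hence $C^\fk_\alpha$ has weights $0$ and $\pm2\alpha$, and its part of weight zero is $\frac12C^\fg_\alpha$. On the complement of the root hyperplanes in $\fa$ define
\[
\nabla^\fk=d-\hbar\sum_{\alpha\in\Sigma^+}C^\fk_\alpha\,d\log\alpha,\qquad
\nabla^\fg=d-\frac\hbar2\sum_{\alpha\in\Sigma^+}C^\fg_\alpha\,d\log\alpha .
\]
They commute with $\fm$ and $\fl$, respectively, and they are equivariant for the normalizer of $\fa$ in $K$.

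Both connections are flat by Kohno's criterion. Indeed, consider an intersection of walls of codimension two, and let $\fk'$ be its centralizer in $\fk$. The sum of the $C^\fk_\alpha$ over the roots vanishing on it is $C^{\fk'}-C^\fm$, which commutes with each summand. The argument for $\fg$ is the same.

On the complex line through $\mu$ and $s_j\mu$ use the coordinate $\zeta=\ba_j$. Let $\gamma_j$ be the path from $\zeta=1$ to $\zeta=-1$ that follows the real axis except for a small half circle below $0$. Denoting the holonomies by $P^\fk$ and $P^\fg$, put
\[
M^\fk_j=n_jP^\fk(\gamma_j)\in\cU(K)\fps,\qquad M^\fg_j=n_jP^\fg(\gamma_j)\in\cU(G)\fps .
\]
These are the generators of the \emph{monodromy representations} of the braid group of $\Sigma$.

\subsection{The quantized enveloping algebra}
We follow the conventions of \cite{Lu,DNTY}. Thus $K_i=K_{\alpha_i}$, $q_i=q^{(\alpha_i,\alpha_i)/2}$ and
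\[
\Delta_h(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta_h(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
Let $\hat U_h$ be the product of the endomorphism algebras of the quantum analogues of the irreducible $G$-modules, so that $\hat U_h/h\hat U_h=\cU(G)$. Let $T_i\in\hat U_h$ be Lusztig's operator $T''_{i,1}$, whose classical limit is $m_i$. We write $T_w(x)=T_wxT_w^{-1}$. The following facts are standard \cite[Chapters 5, 37 and 39]{Lu}.

\begin{enumerate}
\item[(T1)] $T_{r_j}$ acts on $U_h(\fg_X)$ by the diagram automorphism induced by $r_j$. For $D$ as above, $T_{w_D}=T_{r_D}T_{w_X}$ commutes with $T_{w_X}$, and for $i\in D$ we have
\[
T_{w_D}^{-1}(E_i)=-K_{i^*}^{-1}F_{i^*},\qquad T_{w_D}^{-1}(F_i)=-E_{i^*}K_{i^*}.
\]
\item[(T2)] The determinant of $T_i^2$ on an $\fh$-weight space is $\pm q^{a}$, where $a$ is the trace of $\frac{(\alpha_i,\alpha_i)}2(e_if_i+f_ie_i)$ on the classical weight space.
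\item[(T3)] $\Delta_h(T_{r_j}^{-1})=\Theta_j(T_{r_j}^{-1}\otimes T_{r_j}^{-1})$, where $\Theta_j$ is a product of rank one quasi-$R$-matrices over the inversions of $r_j$. So $\Theta_j\equiv1\bmod h$, it commutes with $\Delta(\fh)$, and $\Theta_j-1$ is positive in the second leg. Its component with second leg of $\fh$-weight $\alpha_j$ is $-(q_j-q_j^{-1})F_j\otimes E_j$.
\end{enumerate}

Let $\mathscr R$ be the universal $R$-matrix, normalized as in \cite{DNTY}. It has Cartan part $q^{-t^\fh}$, and it differs from the $R$-matrix of $U_h(\fl)$ by terms that are negative in the second leg.

Let $\Phi_\KZ$ be Drinfeld's associator, recalled in Section \ref{ssec:twists}. By a \emph{Drinfeld pair} we mean an isomorphism $\pi\colon\hat U_h\to\cU(G)\fps$ and a counital element $\cF\in\cU(G\times G)\fps$, both equal to the identity modulo $h$, such that
\[
(\pi\otimes\pi)\Delta_h=\cF\Delta(\pi(\cdot))\cF^{-1},\qquad \cF_{12}\cF_{0,12}\Phi_\KZ=\cF_{01}\cF_{01,2}.
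\]
We quote Drinfeld's theorem in the following form \cite{Dr}, \cite[Sections 3.4 and 4.2]{DNTY}. Drinfeld pairs exist, and they satisfy $(\pi\otimes\pi)(\mathscr R)=\cF_{21}e^{-ht}\cF^{-1}$. The group of elements $v\in1+h\cU(G)\fps$ with $\epsilon(v)=1$ acts on them simply transitively by
\begin{equation}\label{eq:gauge}
(\pi,\cF)\mapsto\bigl(\Ad v\circ\pi,\ (v\otimes v)\cF\Delta(v)^{-1}\bigr).
\end{equation}

Apply this to $\fg_X$, with the form restricted from $\fg$, and denote its associator by $\Phi_X$. The pairs for which $\pi$ is the identity on the Cartan subalgebra form a torsor over a pro-unipotent group. A finite group acting compatibly on such a torsor has a fixed point. We can therefore fix such a pair $(\pi_X,\cF_X)$ that is invariant under all automorphisms of the diagram $X$ preserving root lengths. We extend $\pi_X$ to $U_h(\fl)$ by the identity on $\fz$.

\subsection{The coideal and its quasi-$K$-matrices}
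Let $U_h(\fm)$ be the subalgebra generated by $U_h(\fg_X)$ and $\fh^\theta$. For $j\in I\setminus X$ and $c\in\C\fps$ put
\[
B_j(c)=F_j+c\,T_{w_X}(E_{\tau j})K_j^{-1}.
\]
By \cite[Section 5]{Ko},
\begin{equation}\label{eq:cop}
\Delta_h(B_j(c))-B_j(c)\otimes K_j^{-1}\in U_h(\fm)\mathbin{\hat\otimes}U_h(\fg).
\end{equation}
The \emph{standard Letzter--Kolb coideal} $B$ is generated by $U_h(\fm)$ and the elements
\[
B_j=B_j\bigl(\zeta_jq^{-(\ba_j,\ba_j)}\bigr),
\]
where $\zeta_j\in\C^\times$ is determined by $B_j\equiv f_j+\theta(f_j)\bmod h$. It is denoted by $U^\theta_h(\fg)$ in \cite{DNTY}. The classical limits of these generators generate $\fk$ \cite[Section 2]{Ko}. We let $\hat B\subset\hat U_h$ consist of the elements that act on every finite dimensional module as some element of $B$.

Put also
\[
B_j^\circ=F_j+\zeta_j^\circ q^{-(\ba_j,\ba_j)}K_jT_{w_X}^{-1}(E_{\tau j}),
\]
where $\zeta^\circ_j\in\C^\times$ is determined by $B_j^\circ\equiv B_j\bmod h$. For a $\tau$-stable $D\supset X$, the \emph{quasi-$K$-matrix} $\fX_D\in\hat U_h$ has the following properties. It equals $1$ modulo $h$ and commutes with $U_h(\fm)$. The weights of $\fX_D-1$ lie in
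\[
Q_D=\Bigl(\sum_{l\in D\setminus X}2\Z_{\ge0}\,\ba_l\Bigr)\setminus\{0\},
\]
and
\begin{equation}\label{eq:quasiK}
B_l\fX_D=\fX_DB_l^\circ\qquad(l\in D\setminus X).
\end{equation}
Existence is proved in \cite{BK} for a parameter compatible with the bar involution, where \eqref{eq:quasiK} reads $B_l\fX=\fX\overline{B_l}$. The passage to the standard parameter by a Cartan conjugation, the weights, and regularity at $h=0$ are in \cite[Section 4.5]{DNTY}. The form \eqref{eq:quasiK} of the relation is that of \cite[Section 3]{WZ}.

Write $\fX_j$ for $\fX_D$ with $D=X\cup\{j,\tau j\}$, and put
\[
\bT_j=\fX_jT_{r_j}^{-1}.
\]
These are the operators $\bT'_{j,-1}$ of \cite{WZ} for the distinguished parameter. The only difference is a factor $\pm\ii$ in the parameter on odd orbits, which makes $\fk$ the classical limit.

\section{Connection matrices}\label{sec:analysis}

\subsection{Approximation of holonomies}
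The holonomy of a matrix valued $1$-form $\eta$ along a path means that of $d-\hbar\eta$. Our forms and paths will depend on a parameter $R\to\infty$. A family $X_R$ is \emph{moderate} if each of its coefficients is bounded by a power of $\log R$. We write $X_R\approx Y_R$ if each coefficient of the difference is $O(R^{-\delta})$ for some $\delta>0$. This relation is preserved under multiplication by moderate families.

\begin{Lem}\label{lem:approx}
Assume that $\int|\eta|+\int|\eta'|=O(\log R)$ along a path, and that the integrals of $\eta-\eta'$ over its subpaths are uniformly $O(R^{-\delta})$. Then the holonomies $P$ and $P'$ are moderate, and $P\approx P'$.
\end{Lem}

\begin{proof}
The coefficients of $P^{\pm1}$ and $P'^{\pm1}$ are iterated integrals, so they are moderate, uniformly along the path. Write $\eta-\eta'=d\varphi$, with $\varphi=0$ at the initial point. Integration by parts gives
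\[
P'^{-1}P-1=\hbar\int P'^{-1}(d\varphi)P=\hbar P'^{-1}\varphi P-\hbar^2\int P'^{-1}(\varphi\eta-\eta'\varphi)P ,
\]
and the right hand side is $\approx0$.
\end{proof}

We will apply the lemma to sums of terms $a\,e^{-\ii kf}d\log f$, where $a$ is a matrix, $k\in\mathbb R$ and $f$ is a nonvanishing real function. Such a term has a primitive depending only on $f$. Estimating this primitive, we see that the following changes are allowed.
\begin{enumerate}
\item[(a)] If $k\neq0$ and $|f|\ge R^\delta$, the term can be dropped.
\item[(b)] If $|f|=O(R^{-\delta})$, the exponential can be dropped.
\item[(c)] If $\tilde f/f=1+O(R^{-\delta})$, then $f$ can be replaced by $\tilde f$.
\end{enumerate}

\subsection{One variable}
Let $\Lambda$ be a diagonalizable matrix with real eigenvalues. Decompose a matrix $A$ as $\sum_kA_k$, with $[\Lambda,A_k]=kA_k$, and consider
\begin{equation}\label{eq:ode}
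F'(x)=\Bigl(\ii\Lambda+\frac{\hbar A}{x}\Bigr)F(x).
\end{equation}
Since $n-\hbar\ad A$ is invertible for $n\ge1$, there is a solution $F_0=H_0(x)x^{\hbar A}$ with $H_0$ entire and $H_0(0)=1$.

\begin{Lem}\label{lem:infty}
On the half-plane $\operatorname{Re}x\ge1$, equation \eqref{eq:ode} has a solution $F_\infty=H(x)e^{\ii x\Lambda}x^{\hbar A_0}$ with $H=1+O(1/|x|)$.
\end{Lem}

\begin{proof}
We have to solve $H'=\ii[\Lambda,H]+\hbar(AH-HA_0)/x$. Write $H=\sum_n\hbar^nH^{(n)}$ with $H^{(0)}=1$, and argue by induction on $n$. The function $g=AH^{(n-1)}-H^{(n-1)}A_0$ is bounded, and $g_0=O(1/|x|)$. Put
\[
H^{(n)}_k(x)=-\int_x^\infty e^{\ii k(x-y)}g_k(y)\,\frac{dy}{y}.
\]
Here we integrate along the horizontal ray to the right if $k=0$, and along the vertical ray on which the exponential decays if $k\ne0$. These rays stay in the half-plane, and the integrals are $O(1/|x|)$.
\end{proof}

Define the \emph{connection matrix} $\Omega(\Lambda,A)=F_\infty^{-1}F_0$. Multiplication by $e^{-\ii x\Lambda}$ turns the solutions of \eqref{eq:ode} into flat sections for the form $\sum_kA_ke^{-\ii kx}d\log x$. The holonomy of this form from a small $a>0$ to a large $b$ is therefore
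\begin{equation}\label{eq:hol}
(1+O(1/b))\;b^{\hbar A_0}\,\Omega(\Lambda,A)\,a^{-\hbar A}\,(1+O(a)).
\end{equation}
This characterizes $\Omega(\Lambda,A)$. It shows that $\Omega$ depends only on the components $A_k$, has coefficients in the algebra they generate, and is compatible with homomorphisms. It also shows that $\Omega$ does not change if we add to $A$ an element commuting with $A$ and $\Lambda$.

\begin{Lem}\label{lem:stokes}
The \emph{Stokes matrix}
\[
\cS(\Lambda,A)=\Omega(-\Lambda,A)\,e^{-hA}\,\Omega(\Lambda,A)^{-1}e^{hA_0}
\]
satisfies $\cS_0=1$ and $\cS_k=0$ for $k>0$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:infty} for $-\Lambda$, there is a solution $F_-=H_-(x)e^{\ii x\Lambda}(-x)^{\hbar A_0}$ on $\operatorname{Re}x\le-1$ with $H_-=1+O(1/|x|)$. Continue $F_0$ and $F_\infty$ through the lower half-plane. There $x^{\hbar A}=(-x)^{\hbar A}e^{-hA}$, so $F_\infty=F_-\cS e^{-hA_0}$.

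By the differential equation for $H$, the estimate $H=1+O(1/y)$ extends along the segment $[-1,1]-\ii y$. Hence at $x=-1-\ii y$ we get
\[
\Ad\bigl(e^{\ii x\Lambda}(-x)^{\hbar A_0}\bigr)(\cS)=H_-^{-1}H=1+O(1/y).
\]
As $|e^{\ii kx}|=e^{ky}$, letting $y\to\infty$ proves the lemma.
\end{proof}

\subsection{The twist equations}\label{ssec:twists}
Put $A^\theta=2t^\fk+1\otimes C^\fk$, and define
\[
J=\Omega(1\otimes\mu,t)\in\cU(G\times G)\fps,\qquad J^\theta=\Omega(1\otimes\mu,A^\theta)\in\cU(K\times G)\fps .
\]
Both elements are $\tilde\tau$-invariant and equal $1$ modulo $h$. The element $J$ is counital and commutes with $\Delta(\fl)$. The element $J^\theta$ commutes with the diagonal action of the centralizer of $\fa$ in $K$, and $(\id\otimes\epsilon)(J^\theta)=1$. Since $\Delta(\mu)$ commutes with $t$, we have $J_{21}=\Omega(-1\otimes\mu,t)$. So Lemma \ref{lem:stokes} gives
\begin{equation}\label{eq:R}
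J_{21}e^{-ht}J^{-1}=e^{-ht^\fl}+(\text{terms negative in the second leg}).
\end{equation}

For matrices $a,b,p'$, let $P_\varepsilon$ be the holonomy of $a\,d\log w+b\,d\log(1-w)+p'\,d\log(1+w)$ from $\varepsilon$ to $1-\varepsilon$. Put $\Psi(a,b,p')=\lim_{\varepsilon\to0}\varepsilon^{-\hbar b}P_\varepsilon\,\varepsilon^{\hbar a}$. The convergence holds up to $O(\varepsilon)$ times a power of $\log\varepsilon$. Drinfeld's associator and the cyclotomic associator of \cite{En,DNTY} are
\[
\Phi_\KZ=\Psi(t_{01},t_{12},0),\qquad\Psi_\KZ=\Psi(A^\theta_{01},t_{12},t^\theta_{12}).
\]

\begin{Prop}\label{prop:twist}
We have
\begin{align}
J_{12}J_{0,12}\Phi_\KZ&=\Phi_XJ_{01}J_{01,2},\label{eq:tw1}\\
J_{12}J^\theta_{0,12}\Psi_\KZ&=2^{\hbar(t^\fm_{12}-t^\fa_{12})}\,\Phi_XJ^\theta_{01}J^\theta_{01,2}.\label{eq:tw2}
\end{align}
\end{Prop}

\begin{proof}
We treat both identities at once. Let $(a,b,p,p')$ be $(t_{01},t_{12},t_{02},0)$ or $(A^\theta_{01},t_{12},A^\theta_{02},t^\theta_{12})$, and let $J^\sharp$ be $J$ or $J^\theta$, respectively. On the quadrant $x,y>0$ consider
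\[
\eta=a\,d\log x+b\,d\log y+p\,d\log(x+y)+p'\,d\log(2x+y).
\]
The sum $a+b+p+p'$ commutes with each summand, so $\eta\wedge\eta=0$. Put
\[
\tilde\eta=e^{-\ii\Lambda}\eta\,e^{\ii\Lambda},\qquad \Lambda=x\mu_1+(x+y)\mu_2,
\]
where the indices of $\mu$ denote legs. In legs $1$ and $2$, the components of $a,b,p,p'$ have weights of the form $(\lambda,0)$, $(-\lambda,\lambda)$, $(0,\lambda)$ and $(\lambda,\lambda)$. Hence $\tilde\eta$ is a sum of terms $e^{-\ii kf}d\log f$ with constant matrix coefficients, where $f$ is one of $x$, $y$, $x+y$, $2x+y$. So $\tilde\eta$ is closed and $\tilde\eta\wedge\tilde\eta=0$. In other words, it defines a flat connection.

Consider the hexagon with vertices
\[
v_1=(R^{-2},R^{-1}),\ \ v_2=(R^{-2},R^2),\ \ v_3=(R,R^2),\ \ v_4=(R^2,R),\ \ v_5=(R^2,R^{-2}),\ \ v_6=(R^{-1},R^{-2}).
\]
We claim that the holonomy along each edge is $\approx R^{\hbar u}ZR^{\hbar u'}$, for constant matrices $u,u'$ and the following elements $Z$.
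\begin{itemize}
\item $v_1\to v_2$. By (c) we may put $x=0$. By \eqref{eq:hol}, $Z=\Omega(\mu_2,b+p+p')=J^\sharp_{01,2}$.
\item $v_2\to v_3$. By (c) only the term with $a$ matters, and $Z=J^\sharp_{01}$.
\item $v_3\to v_4$. By (a) only the parts of weight zero matter. As $x+y$ is constant, in the variable $w=x/(x+y)$ we get $Z=\Psi(a_0,b_0,p'_0)$.
\item $v_1\to v_6$. By (b) we may replace $\tilde\eta$ by $\eta$, and $Z=\Psi(a,b,p')$.
\item $v_6\to v_5$. By (c) we may put $y=0$, and $Z=\Omega(\mu_1+\mu_2,a+p+p')$. The residue is $t_{0,12}$ in the first case. In the second it is $A^\theta_{0,12}-t_{12}$, and $t_{12}$ commutes with $A^\theta_{0,12}$ and $\mu_1+\mu_2$. So $Z=J^\sharp_{0,12}$.
\item $v_5\to v_4$. By (c) only the term with $b$ matters, and $Z=J_{12}$.
\end{itemize}
By flatness, the two resulting products from $v_1$ to $v_4$ are related by $\approx$. Their coefficients are polynomials in $\log R$, so they coincide. Taking constant terms gives
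\[
J_{12}J^\sharp_{0,12}\Psi(a,b,p')=\Psi(a_0,b_0,p_0')J^\sharp_{01}J^\sharp_{01,2}.
\]

It remains to compute $\Psi(a_0,b_0,p'_0)$. Summands of $a_0$ or $b_0$ that commute with all three arguments do not contribute to it. In the first case we get $\Psi(t^\fl_{01},t^\fl_{12},0)=\Phi_X$.

In the second case $a_0=2t^\fm_{01}+(C^\fk_0)_1$, where $C^\fk_0$ is the weight zero part of $C^\fk$. This part commutes with $\fl$ and can be dropped. What is left is the form
\[
t^\fm_{01}\,d\log w^2+t^\fm_{12}\,d\log(1-w^2)+t^\fa_{12}\,d\log\frac{1-w}{1+w}.
\]
In the variable $w^2$ the first two terms give the KZ-equation for $\fm$, and the last term commutes with them. Comparing the normalizations at $w=1$, we get $2^{\hbar(t^\fm_{12}-t^\fa_{12})}\Phi_X$.
\end{proof}

\subsection{Crossing a wall}
Put $u_0=\Omega(\mu,C^\fk)=(\epsilon\otimes\id)(J^\theta)$.

\begin{Prop}\label{prop:wall}
For every $j\in I\setminus X$ we have
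\[
J\Delta(M^\fg_j)J^{-1}=\Theta'_j\,(M^\fg_j\otimes M^\fg_j),\qquad u_0M^\fk_ju_0^{-1}=\cS'_j\,M^\fg_j,
\]
where $\Theta_j'-1$ is positive in the second leg, and the weights of $\cS'_j-1$ are positive even multiples of $\ba_j$.
\end{Prop}

\begin{proof}
We again consider two cases. In the first, $A=t$, $N_\alpha=\frac12\Delta(C^\fg_\alpha)$, and $\fa$ acts in the second leg, to which all weights refer. In the second, $A=C^\fk$ and $N_\alpha=C^\fk_\alpha$. In both cases $A$ commutes with every $N_\alpha$, the weights of $N_\alpha$ are multiples of $\alpha$, and $A-\sum_\alpha N_\alpha$ has weight zero.

Denote by $P$ the holonomy of $\sum_\alpha N_\alpha\,d\log\alpha$, and by $P^0$ that of its weight zero part. Thus $P^0$ is $P^\fg\otimes P^\fg$ in the first case and $P^\fg$ in the second, and it commutes with $A_0$. Write $\Omega_\nu=\Omega(\nu,A)$ and $\gamma=\gamma_j$. We will prove that
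\begin{equation}\label{eq:wall}
\Omega_{s_j\mu}P(\gamma)\Omega_\mu^{-1}=P^0(\gamma)+(\text{terms whose weights are negative multiples of }\ba_j),
\end{equation}
with only even multiples in the second case. The proposition then follows on multiplying by $n_j$ on the left, since $n_j\Omega_{s_j\mu}=\Omega_\mu n_j$ and $s_j\ba_j=-\ba_j$.

For regular $\nu\in\fa$ and $x>0$ consider
\[
\tilde\eta=e^{-\ii x\nu}\Bigl(A\,d\log x+\sum_\alpha N_\alpha\,d\log\alpha(\nu)\Bigr)e^{\ii x\nu}.
\]
Its terms of nonzero weight have the form $e^{-\ii kf}d\log f$ with $f=x\alpha(\nu)$. So $\tilde\eta$ defines a flat connection, as in the previous proof. Let $Q_x$ be its holonomy along $\gamma\times\{x\}$. Then $Q_{1/R}\approx P(\gamma)$, and $P(\gamma)$ commutes with $A$. Flatness on $\gamma\times[1/R,R]$ and \eqref{eq:hol} give
\begin{equation}\label{eq:QR}
Q_R\approx R^{\hbar A_0}\,\Omega_{s_j\mu}P(\gamma)\Omega_\mu^{-1}\,R^{-\hbar A_0}.
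\end{equation}

To compute $Q_R$, shrink the half circle of $\gamma$ to radius $1/R$. Divide the path into three consecutive parts $\gamma',\gamma'',\gamma'''$, where $\gamma''$ is the part with $|\zeta|\le R^{-1/2}$. On $\gamma'$ and $\gamma'''$ all roots are real, and $R|\alpha|$ is at least a constant multiple of $R^{1/2}$. By (a), the holonomy there is $\approx P^0$.

On $\gamma''$ all the exponentials are bounded. The terms coming from roots not proportional to $\ba_j$ have total variation $O(R^{-1/2})$ and can be dropped. In the variable $R\zeta$, the remaining terms give the form associated with \eqref{eq:ode} for the residue $N=N_{\ba_j}+N_{2\ba_j}$ and $\Lambda=\frac12\ba_j^\vee$. Here $N_{2\ba_j}=0$ if $2\ba_j\notin\Sigma$. By \eqref{eq:hol} and the proof of Lemma \ref{lem:stokes},
\[
Q_R\approx P^0(\gamma''')\;R^{\hbar N_0/2}\,\cS(\Lambda,N)\,e^{-hN_0}R^{-\hbar N_0/2}\;P^0(\gamma').
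\]
The coefficients of $\cS(\Lambda,N)$ lie in the algebra generated by the weight components of $N$. So by Lemma \ref{lem:stokes} the nonzero weights of the right hand side are as in \eqref{eq:wall}. Its part of weight zero is $\approx P^0(\gamma)$, because $P^0(\gamma'')\approx e^{-hN_0}$. Comparing with \eqref{eq:QR} weight by weight, we obtain \eqref{eq:wall}.
\end{proof}

\section{Recognition of the quantum group}\label{sec:qg}

Put $\cF=\cF_XJ$.

\begin{Prop}\label{prop:pair}
There is an isomorphism $\pi$ extending $\pi_X$ such that $(\pi,\cF)$ is a Drinfeld pair.
\end{Prop}

\begin{proof}
Take any Drinfeld pair $(\pi',\cF')$. In each block, $\pi'|_{U_h(\fl)}$ and $\pi_X$ deform the same semisimple representation without changing its $\fz$-weights, so they are conjugate. By \eqref{eq:gauge} we may thus assume that $\pi'$ extends $\pi_X$. Then $J'=\cF_X^{-1}\cF'$ commutes with $\Delta(\fl)$ and satisfies \eqref{eq:tw1}. It also satisfies \eqref{eq:R}, by the form of $\mathscr R$.

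Suppose that $J'=J+h^n\xi$ modulo $h^{n+1}$. By \eqref{eq:tw1}, $\xi_{12}+\xi_{0,12}=\xi_{01}+\xi_{01,2}$. By \eqref{eq:R}, $\xi_{21}-\xi$ is negative in the second leg. It is also antisymmetric and of total weight zero, so it vanishes.

Hence $\xi=v\otimes1+1\otimes v-\Delta(v)$ for some $v$, and $\epsilon(v)=0$. Averaging over a compact form of the Levi subgroup, we can make $v$ commute with $\fl$. After the transformation \eqref{eq:gauge} by $1-h^nv$, the map $\pi'$ still extends $\pi_X$, and $J'\equiv J$ modulo $h^{n+1}$. Induction on $n$ finishes the proof.
\end{proof}

From now on we use $\pi$ to identify $\hat U_h$ with $\cU(G)\fps$. We are still free to compose $\pi$ with $\Ad e^y$ for $y\in h\fz\fps$.

\begin{Lem}\label{lem:grouplike}
Let $Y\equiv1\bmod h$ commute with $\fl$, and assume that $\Delta_h(Y)\Theta=\Theta'(Y\otimes Y)$. Here $\Theta$ and $\Theta'$ equal $1$ modulo $h$ and commute with $\Delta(\fh)$, while $\Theta-1$ and $\Theta'-1$ are positive in the second leg. Then $Y\in\exp(h\fz\fps)$.
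\end{Lem}

\begin{proof}
Suppose that $Y=1+h^nx$ modulo $h^{n+1}$. Then $\Delta(x)-x\otimes1-1\otimes x$ is the coefficient of $h^n$ in $\Theta'-\Theta$. It is symmetric, of total weight zero, and positive in the second leg, so it vanishes. Thus $x\in\fg$, and $x\in\fz$ because it commutes with $\fl$. Replace $Y$ by $Ye^{-h^nx}$ and continue.
\end{proof}

The automorphism $\tilde\tau$ makes sense for $U_h(\fg)$ too, and we can arrange that $\pi$ intertwines the two. Indeed, $\cF$ is $\tilde\tau$-invariant, so $\tilde\tau\pi\tilde\tau^{-1}$ also satisfies Proposition \ref{prop:pair}. By \eqref{eq:gauge} it equals $\Ad v\circ\pi$ for a group-like $v$ commuting with $\fl$. By Lemma \ref{lem:grouplike}, $v=e^y$ with $y\in h\fz\fps$. As $\tilde\tau^2$ is conjugation by an element of the torus, $y+\tau y=0$. Then $\Ad e^{y/2}\circ\pi$ is equivariant.

We assume this from now on. The remaining freedom is to compose $\pi$ with $\Ad e^y$ for $y\in h\fa\fps$.

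\begin{Prop}\label{prop:lusztig}
For every $j\in I\setminus X$ we have $M^\fg_j=e^{y_j}T_{r_j}^{-1}$ for some $y_j\in h\C\fps\,\ba_j^\vee$.
\end{Prop}

\begin{proof}
Conjugation by $M_j^\fg$ acts on $\fl$ as $\Ad n_j$, which is a diagram automorphism on $\fg_X$. By (T1) and the invariance of $\pi_X$, the element $Y=M_j^\fg T_{r_j}$ commutes with $\fl$. By the invariance of $\cF_X$ and Proposition \ref{prop:wall},
\[
\Delta_h(M_j^\fg)=\cF_X\Theta'_j\cF_X^{-1}(M_j^\fg\otimes M_j^\fg).
\]
Together with (T3) this shows that Lemma \ref{lem:grouplike} applies to $Y$. So $Y=e^{y_j}$ with $y_j\in h\fz\fps$. On both $M^\fg_j$ and $T_{r_j}^{-1}$ the map $\tilde\tau$ acts as $\Ad g$. Hence $\tau y_j=y_j$, that is, $y_j\in h\fa\fps$.

We have $(M_j^\fg)^2=e^{y_j+s_jy_j}T_{r_j}^{-2}$. Let us compare determinants on an $\fh$-weight space. Let $a$ be the trace there of $C^\fg_{\ba_j}+C^\fg_{2\ba_j}$. Up to the factor $n_j^2$, the operator $(M_j^\fg)^2$ is the holonomy along a loop going once clockwise around the wall of $\ba_j$. So its determinant is $\pm q^{-a}$. On the other hand, as $r_j$ is an involution, a reduced word gives
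\[
T_{r_j}^2=T_{i_1}\cdots T_{i_N}T_{i_N}\cdots T_{i_1}.
\]
By (T2), each inversion of $r_j$ contributes one factor to the determinant, and the product is $\pm q^{a}$. Therefore all weights vanish on $y_j+s_jy_j$, and $y_j$ is proportional to $\ba_j^\vee$.
\end{proof}

\section{Recognition of the coideal}\label{sec:coideal}

Put
\begin{equation}\label{eq:G}
\varkappa=2^{-\hbar(C^\fm-C^\fa)/2},\qquad\cG=\cF_X(1\otimes\varkappa)J^\theta\in\cU(K\times G)\fps,\qquad u=(\epsilon\otimes\id)(\cG)=\varkappa u_0 .
\end{equation}
The element $\varkappa$ is central in $U(\fl)\fps$, and $\Delta(\varkappa)=(\varkappa\otimes\varkappa)2^{-\hbar(t^\fm-t^\fa)}$. Using \eqref{eq:tw2} and the invariance properties of $J$ and $J^\theta$, we compute
\begin{equation}\label{eq:strict}
\cF_{12}\cG_{0,12}\Psi_\KZ=(\cF_X)_{12}(\cF_X)_{0,12}\Phi_X\,\varkappa_1\varkappa_2\,J^\theta_{01}J^\theta_{01,2}=\cG_{01}\cG_{01,2}.
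\end{equation}
Since $\Psi_\KZ$ commutes with the diagonal action of $K$, the map $\alpha_h=\cG\Delta(\cdot)\cG^{-1}$ on $\cU(K)\fps$ satisfies $(\alpha_h\otimes\id)\alpha_h=(\id\otimes\Delta_h)\alpha_h$. Applying the counit to the first leg we get
\begin{equation}\label{eq:coaction}
\Delta_h(uxu^{-1})=(\Ad u\otimes\id)\alpha_h(x)\qquad(x\in\cU(K)\fps).
\end{equation}
Thus
\[
B'=u\,\cU(K)\fps\,u^{-1}
\]
is a right coideal of $\hat U_h$ in the completed sense. It contains $U_h(\fm)$, because $u$ commutes with $\fm$, and it is $\tilde\tau$-invariant. Note that if $x\in B'$ is divisible by $h^n$ in $\hat U_h$, then $h^{-n}x\in B'$.

\begin{Lem}\label{lem:iwasawa}
The only positive element of $B'$ is zero.
\end{Lem}

\begin{proof}
The leading coefficient of such an element lies in $\cU(K)$, so it is fixed by $\theta$. It is then both positive and negative.
\end{proof}

Put $S_j=uM_j^\fk u^{-1}\in B'$. As $M_j^\fg$ commutes with $\varkappa$, Proposition \ref{prop:wall} gives
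\begin{equation}\label{eq:S}
S_j=\cS_jM^\fg_j,\qquad \cS_j=\varkappa\cS'_j\varkappa^{-1}.
\end{equation}
The element $\cS_j$ equals $1$ modulo $h$. It commutes with $\fm$, since both $S_j$ and $M^\fg_j$ act on $\fm$ as $\Ad n_j$.

\begin{Prop}\label{prop:coideal}
After composing $\pi$ with $\Ad e^y$ for a suitable $y\in h\fa\fps$, we have $B'=\hat B$.
\end{Prop}

\begin{proof}
We first find elements of $B'$ with prescribed lowest terms. By \eqref{eq:S}, Proposition \ref{prop:lusztig} and (T3),
\[
\Xi:=\Delta_h(S_j)\bigl(S_j^{-1}\otimes(M^\fg_j)^{-1}\bigr)=\Delta_h(\cS_j)\,\Theta_j\,(\cS_j^{-1}\otimes1).
\]
The first expression shows that the first leg of $\Xi$ lies in $B'$. The second shows that $\Xi\equiv1\bmod h$, that $\Xi$ commutes with $\Delta(\fh^\theta)$, and that the total weights of $\Xi-\Theta_j$ are positive even multiples of $\ba_j$.

Choose a $\C\fps$-linear functional $\phi$ on one block of $\hat U_h$ that is supported in the $\fh$-weight $\alpha_j$ and satisfies $\phi(E_j)=1$. Put
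\[
b_j=-(q_j-q_j^{-1})^{-1}(\id\otimes\phi)(\Xi)\in B'.
\]
By (T3), the weights of $b_j-F_j$ are positive odd multiples of $\ba_j$. Also, $b_j$ has the same $\fh^\theta$-weight as $F_j$. By the argument of Lemma \ref{lem:iwasawa}, $b_j\equiv f_j+\theta(f_j)\bmod h$.

We claim that $b_j=B_j(c_j)$ for some $c_j\in\C\fps$. Suppose that $b_j=B_j(c)+h^nx$ modulo $h^{n+1}$ for some $n\geq1$. Then the weights of $x$ are positive odd multiples of $\ba_j$. By \eqref{eq:cop}, the first leg of
\[
\Delta_h(b_j-B_j(c))-(b_j-B_j(c))\otimes K_j^{-1}
\]
lies in $B'$. Its coefficient of $h^n$, which is $\Delta(x)-x\otimes1$, is therefore fixed by $\theta\otimes\id$.

With $v=x-\theta(x)$ this says that $\Delta(x)-(\theta\otimes\id)\Delta(x)=v\otimes1$. By cocommutativity we also have $\Delta(x)-(\id\otimes\theta)\Delta(x)=1\otimes v$. Applying $\theta\otimes\id$ to the second identity and adding the first, we get $\Delta(v)=v\otimes1+1\otimes v$. So $v\in\fg$, and its positive part $x$ lies in $\fg$ as well.

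It follows that $x$ has weight $\ba_j$. Its $\fh^\theta$-weight is that of $f_j$, so $x$ is a multiple of $\theta(f_j)$. We can thus absorb $h^nx$ into $c$, and the claim follows by induction.

By Lemma \ref{lem:iwasawa}, $\tilde\tau(b_j)$ is a constant multiple of $b_{\tau j}$. Hence $c_j/c_{\tau j}$ does not depend on $h$, that is, $c_j/\zeta_j=c_{\tau j}/\zeta_{\tau j}$. Conjugation by $e^y$, $y\in h\fa\fps$, maps $B_j(c)$ to a multiple of $B_j(e^{2\ba_j(y)}c)$. As the simple restricted roots form a basis of $\fa^*$, we can therefore achieve that $b_j=B_j$ for all $j$.

Now $B\subset B'$. On any finite dimensional module the two algebras have the same image modulo $h$, namely that of $U(\fk)$. By Nakayama's lemma they have the same image, so $\hat B=B'$.
\end{proof}

We fix this choice of $\pi$. Proposition \ref{prop:lusztig} remains valid for it. The next result characterizes the quasi-$K$-matrices by triangularity.

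\begin{Prop}\label{prop:unique}
Let $D\supset X$ be $\tau$-stable, and let $y\in h\fa\fps$ be a combination of the coroots $\ba_l^\vee$, $l\in D\setminus X$. Assume that $Y\equiv1\bmod h$ commutes with $\fm$, that the weights of $Y-e^y$ lie in $Q_D$, and that $YT_{r_D}^{-1}\in\hat B$. Then $y=0$ and $Y=\fX_D$.
\end{Prop}

\begin{proof}
Put $N=T_{w_X}^{-2}T_{r_D}^{-1}=T_{w_X}^{-1}T_{w_D}^{-1}$. The element $T_{w_X}$ lies in $\hat B$ and commutes with $Y$. So $YN\in\hat B$, and in particular the classical limit of $N$ lies in $K$.

Take $i\in D\setminus X$, and put $l=(\tau i)^*$ and $\beta=w_X\alpha_{\tau l}$. Write $B_i=B_i(c_i)$. By (T1),
\begin{align*}
NB_iN^{-1}&=-\bigl(T_{w_X}^{-1}(E_{\tau l})+c_iK_l^{-1}F_l\bigr)K_\beta\\
&=-c_iq^{(\alpha_l,\alpha_l)}\bigl(F_l+c_i^{-1}q^{-(\alpha_l,\alpha_l+\beta)}K_lT_{w_X}^{-1}(E_{\tau l})\bigr)K_{\beta-\alpha_l}.
\end{align*}
We have $(\alpha_l,\alpha_l+\beta)=2(\ba_l,\ba_l)=2(\ba_i,\ba_i)$, and the classical limit of the expression lies in $\fk$. Hence the element in the last parentheses is $B_l^\circ$. The factor $K_{\beta-\alpha_l}$ belongs to $U_h(\fm)$.

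It follows that $YB_l^\circ Y^{-1}\in\hat B$ for all $l\in D\setminus X$. This element equals $e^{-\ba_l(y)}F_l$ plus a positive element, so by Lemma \ref{lem:iwasawa} it equals $e^{-\ba_l(y)}B_l$. By \eqref{eq:quasiK}, the element $Z=Y\fX_D^{-1}$ satisfies
\[
ZB_lZ^{-1}=e^{-\ba_l(y)}B_l\qquad(l\in D\setminus X),
\]
and it commutes with $\fm$.

Suppose that $Z=1+h^nx$ modulo $h^{n+1}$, with $x\neq0$. The weight zero part $x_0$ of $x$ is the coefficient of $h^n$ in $y$, and the other weights of $x$ lie in $Q_D$. The operator $\ad x$ kills $\fm$ and multiplies $f_l+\theta(f_l)$ by $-\ba_l(x_0)$. These elements for $l$ and $\tau l$ generate the $\fm$-module $\fk\cap(\fg_{\ba_l}+\fg_{-\ba_l})$. So $\ad x$ acts on this space by the scalar $-\ba_l(x_0)$.

On the other hand, $\ad x$ is skew-symmetric for the trace form of the adjoint representation, and this form is nondegenerate on the space in question. Hence $\ba_l(x_0)=0$ for all $l\in D\setminus X$, which means that $x_0=0$.

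So $x$ commutes with $\fm$ and with all $f_l+\theta(f_l)$, $l\in D\setminus X$. A nonzero weight component of $x$ of minimal height then commutes with $f_i$ for all $i\in D$. Its $\fh$-weight $\lambda$ therefore satisfies $(\lambda,\alpha_i)\le0$ for $i\in D$. But $\lambda$ vanishes on $\fh^\theta$ and restricts to an element of $Q_D$, so it is a nonzero combination of these $\alpha_i$ with nonnegative coefficients. This gives $(\lambda,\lambda)\le0$, a contradiction. Thus $Z=1$.
\end{proof}

\section{Comparison theorems}\label{sec:comparison}

\subsection{The formal case}

\begin{Thm}\label{thm:main}
Let $\fk<\fg$ be any symmetric pair, and let $\cF=\cF_XJ$, $\cG$ and $u$ be as in \eqref{eq:G}. There is an isomorphism $\pi\colon\hat U_h\to\cU(G)\fps$ such that $(\pi,\cF)$ is a Drinfeld pair and the following hold for all $j\in I\setminus X$:
\begin{enumerate}
\item[(i)] $\pi(T_{r_j}^{-1})=M_j^\fg$;
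\item[(ii)] $\pi(\hat B)=u\,\cU(K)\fps\,u^{-1}$, and the resulting coaction on $\cU(K)\fps$ is the twisting by $(\cF,\cG)$ of the quasi-coaction $(\cU(K)\fps,\Delta,\Psi_\KZ)$;
\item[(iii)] $\pi(\bT_j)=u\,M_j^\fk\,u^{-1}$.
\end{enumerate}
\end{Thm}

\begin{proof}
Part (ii) is Proposition \ref{prop:coideal} together with \eqref{eq:strict} and \eqref{eq:coaction}. By \eqref{eq:S} and Proposition \ref{prop:lusztig},
\[
uM_j^\fk u^{-1}=\cS_je^{y_j}T_{r_j}^{-1}\in\hat B .
\]
Proposition \ref{prop:unique} for $D=X\cup\{j,\tau j\}$ gives $y_j=0$ and $\cS_j=\fX_j$. This proves (i) and (iii).
\end{proof}

The map $\Ad u^{-1}\circ\pi$ is the isomorphism required in Theorem \ref{thm:A}. Note that we have not assumed the braid relations for the $\bT_j$. They follow from (iii).

\begin{Cor}\label{cor:stokes}
The quasi-$K$-matrix of $B$ is given by $\pi(\fX_I)=\varkappa\,\cS(-\mu,C^\fk)\,\varkappa^{-1}$.
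\end{Cor}

\begin{proof}
Take a reduced word $s_{j_1}\cdots s_{j_N}$ for the longest element of the restricted Weyl group, and put $n=n_{j_1}\cdots n_{j_N}$. Moving the Lusztig operators to the right, we get $\bT_{j_1}\cdots\bT_{j_N}=YT_{r_I}^{-1}$, where $Y$ is a product of conjugates of the $\fX_{j_k}$. The roots $s_{j_1}\cdots s_{j_{k-1}}\ba_{j_k}$ are positive, so $Y$ satisfies the assumptions of Proposition \ref{prop:unique} with $D=I$ and $y=0$. Hence $Y=\fX_I$.

The corresponding path from $\mu$ to $-\mu$ is homotopic to $e^{-\ii\vartheta}\mu$, $0\le\vartheta\le\pi$. Therefore
\[
M^\fk_{j_1}\cdots M^\fk_{j_N}=e^{-h(C^\fk-C^\fm)}n,\qquad M^\fg_{j_1}\cdots M^\fg_{j_N}=e^{-h(C^\fk_0-C^\fm)}n .
\]
We have $n\,\Omega(\mu,C^\fk)\,n^{-1}=\Omega(-\mu,C^\fk)$. The elements $\varkappa$ and $n$ commute with each other and with $C^\fk_0$, and $C^\fm$ commutes with all the factors. So Theorem \ref{thm:main} gives
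\[
\pi(\fX_I)=\varkappa\,\Omega(\mu,C^\fk)\,e^{-hC^\fk}\,\Omega(-\mu,C^\fk)^{-1}e^{hC^\fk_0}\,\varkappa^{-1}.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm:B}. The identity $Y=\fX_I$ above is the factorization of the quasi-$K$-matrix of \cite{DK,WZ}. It now becomes the factorization of a Stokes matrix into contributions of the walls.

\begin{Rem}
Part (ii) shows that in every Hermitian case the standard coideal corresponds to the unshifted associator $\Psi_\KZ$. In \cite{DNTY} this was checked in type AIII.
\end{Rem}

\subsection{The analytic case}\label{ssec:analytic}
Fix a finite dimensional $\fg$-module $V$. The monodromy operators $M_j^\fk$ on $V$ are entire functions of $h$. In a suitable basis of $V_q$, the operators $\bT_j$ are rational functions of a root $q^{1/d}=e^{h/d}$, and they are defined for all $q>0$, see \cite{DM} and \cite[Section 5.4]{DNTY}.

\begin{Thm}\label{thm:analytic}
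The representations of the relative braid group on $V$ by the $M_j^\fk$ and on $V_q$ by the $\bT_j$ are equivalent for all real $h$, and for all $h\in\C$ outside a discrete set.
\end{Thm}

\begin{proof}
Both representations are defined over the field of meromorphic functions of $h$. By Theorem \ref{thm:main} they become equivalent over the larger field $\C((h))$. So the determinant is a nonzero polynomial on the space of meromorphic intertwiners, and there is an invertible meromorphic intertwiner. This proves the second assertion.

The characters of the two representations agree for all real $h$, by analyticity. It remains to show that both representations are then completely reducible. For this it suffices to check that their generators are normal operators, since then they generate $*$-algebras.

Equip $V$ with a scalar product invariant under the compact form of $G$. The operators $C^\fk_\alpha$ are self-adjoint and $\hbar$ is purely imaginary, so the holonomy along real paths is unitary. By equivariance, $M_j^\fk$ is thus unitarily equivalent to $n_j$ times the holonomy along the half circle of $\gamma_j$. As the radius tends to zero, this product converges to $n_j\exp(-h(C^\fk_{\ba_j}+C^\fk_{2\ba_j}))$, which is normal. Hence $M_j^\fk$ is normal.

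On the quantum side we use the involution $E_i^*=F_iK_i$, $K_i^*=K_i$, and first work formally. The algebra $B$ is $*$-invariant \cite[Section 4.1]{DNTY}. Conjugations by $T_i$ and $T_i^*$ agree on $E_i$, $F_i$ and $K_i$. So on each irreducible $U_{q_i}(\mathfrak{sl}_2)$-module, where $T_i$ is a real matrix, we have $T_i^*=\pm T_i$, with the same sign as for $m_i$. It follows that $(T_{r_j}^{-1})^*=n_j^{-2}T_{r_j}^{-1}$, and hence
\[
n_j^2\,\bT_j^*=T_{r_j}^{-1}(\fX_j^*)\;T_{r_j}^{-1},
\]
where the first factor on the right is the image of $\fX_j^*$ under the automorphism $T_{r_j}^{-1}$. The element $n_j^2\in K$ centralizes $\fa$. So it commutes with $u$ and lies in $\hat B$. Proposition \ref{prop:unique} now gives $n_j^2\bT_j^*=\bT_j$. Taking adjoints we also get $\bT_j^*n_j^2=\bT_j$, so $\bT_j$ commutes with $\bT_j^*$. This identity specializes to every $q>0$.
\end{proof}

\begin{thebibliography}{DNTY}

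\bibitem[AT]{AT} A. Appel and V. Toledano Laredo, \emph{Monodromy of the Casimir connection of a symmetrisable Kac--Moody algebra}, Invent. Math. 236 (2024).

\bibitem[BK]{BK} M. Balagovi\'c and S. Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. Reine Angew. Math. 747 (2019).

\bibitem[BW]{BW} H. Bao and W. Wang, \emph{A new approach to Kazhdan--Lusztig theory of type B via quantum symmetric pairs}, Ast\'erisque 402 (2018).

\bibitem[Bo]{Bo} P. Boalch, \emph{$G$-bundles, isomonodromy, and quantum Weyl groups}, Int. Math. Res. Not. (2002).

\bibitem[BM]{BM} E. Bodish and I. Motorin, \emph{A Kohno--Drinfeld theorem for iquantum Weyl groups}, arXiv:2608.06473.

\bibitem[DM]{DM} K. De Commer and M. Matassa, \emph{Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices}, Adv. Math. 366 (2020).

\bibitem[DNTY]{DNTY} K. De Commer, S. Neshveyev, L. Tuset and M. Yamashita, \emph{Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik--Zamolodchikov equations and Letzter--Kolb coideals}, arXiv:2009.06018.

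\bibitem[DK]{DK} L. Dobson and S. Kolb, \emph{Factorisation of quasi K-matrices for quantum symmetric pairs}, Selecta Math. 25 (2019).

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990).

\bibitem[En]{En} B. Enriquez, \emph{Quasi-reflection algebras and cyclotomic associators}, Selecta Math. 13 (2007).

\bibitem[FMTV]{FMTV} G. Felder, Y. Markov, V. Tarasov and A. Varchenko, \emph{Differential equations compatible with KZ equations}, Math. Phys. Anal. Geom. 3 (2000).

\bibitem[Ko]{Ko} S. Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. 267 (2014).

\bibitem[KP]{KP} S. Kolb and J. Pellegrini, \emph{Braid group actions on coideal subalgebras of quantized enveloping algebras}, J. Algebra 336 (2011).

\bibitem[Le]{Le} G. Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra 220 (1999).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

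\bibitem[MT]{MT} J. Millson and V. Toledano Laredo, \emph{Casimir operators and monodromy representations of generalised braid groups}, Transform. Groups 10 (2005).

\bibitem[TL1]{TL1} V. Toledano Laredo, \emph{A Kohno--Drinfeld theorem for quantum Weyl groups}, Duke Math. J. 112 (2002).

\bibitem[TL2]{TL2} V. Toledano Laredo, \emph{Quasi-Coxeter algebras, Dynkin diagram cohomology and quantum Weyl groups}, Int. Math. Res. Pap. (2008).

\bibitem[TL3]{TL3} V. Toledano Laredo, \emph{Quasi-Coxeter quasitriangular quasibialgebras and the Casimir connection}, arXiv:1601.04076.

\bibitem[TX]{TX} V. Toledano Laredo and X. Xu, \emph{Stokes phenomena, Poisson--Lie groups and quantum groups}, Adv. Math. 429 (2023).

\bibitem[WZ]{WZ} W. Wang and W. Zhang, \emph{An intrinsic approach to relative braid group symmetries on $\imath$quantum groups}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem[WZ2]{WZ2} W. Wang and W. Zhang, \emph{Relative braid group symmetries on modified iquantum groups and their modules}, preprint (2025).

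\bibitem[Xu]{Xu} X. Xu, \emph{Stokes phenomenon and reflection equations}, Comm. Math. Phys. 398 (2023).

\end{thebibliography}

\end{document}
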